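\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\CO}{\mathcal O}\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\begin{document}

\title{Prime Fano Fourfolds of K3 Type with Twenty Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct six new families of smooth Fano fourfolds of Picard rank one and index one with $h^{3,1}=1$. In each family the very general member has a transcendental lattice of rank $22$, and the period map dominates a $20$-dimensional modular variety. The Hodge structures obtained are those of the general polarized hyperk\"ahler fourfolds of $K3^{[2]}$ type of square $4$, and of squares $14$ and $22$ with divisibility $2$. The last are the Debarre--Voisin fourfolds. Our examples are hyperplane sections of fivefolds obtained by unprojecting del Pezzo divisors.
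\end{abstract}

\section*{Introduction}
A smooth Fano fourfold is of \emph{K3 type} if $h^{3,1}=1$. In \cite{BD}, Beauville and Donagi identified the primitive cohomology of a cubic fourfold with that of a hyperk\"ahler fourfold with a polarization of square $6$. Both fill out a period domain of dimension $20$. Gushel--Mukai fourfolds play the same role for square $2$, see \cite{DK}. Further examples have been sought ever since; a survey is \cite{Fa}. The search in \cite{BFMT} produced $64$ families, most of which owe their K3 structure to a cubic, a Gushel--Mukai fourfold or a K3 surface. In Picard rank one we know of just one other example in the literature, K\"uchle's family (c5), see \cite{Kue} and \cite{Kuz}.

In this paper we construct six more.
\begin{center}
\begin{tabular}{|l|c|c|c|c|l|}\hline
Name & $(-K)^4$ & $h^0(-K)$ & $h^{2,2}$ & $\delta$ & Constructed from\\ \hline
$X_{39}$ & 39 & 14 & 31 & 8 & two cubic scrolls in $\PP^4$\\
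$X_{43}$ & 43 & 15 & 31 & 7 & a quintic scroll in $Q_1\cap Q_2\subset\PP^6$\\
$X_{48}$ & 48 & 16 & 28 & 8 & two quadric surfaces in $Q_1\cap Q_2\subset\PP^6$\\
$X_{52}$ & 52 & 17 & 28 & 7 & a fourfold in $Fl(2,3;5)$\\
$X_{53}$ & 53 & 17 & 25 & 11 & two cubic scrolls in $G(2,5)\cap\PP^7$\\
$X_{71}$ & 71 & 21 & 23 & 7 & a cubic scroll in a Mukai fourfold $V_{18}$\\ \hline
\end{tabular}
\end{center}
Here $Q_1$ and $Q_2$ are quadrics. Our main result, Theorem \ref{main}, says that these fourfolds have $\Pic X=\ZZ K_X$ and $h^{3,1}=1$, and that their periods fill out the $20$-dimensional domain of an even lattice of signature $(20,2)$ and determinant $\delta$. The determinants for cubics and Gushel--Mukai fourfolds are $3$ and $4$, so our lattices differ from theirs even up to rational similarity. They are the primitive lattices of hyperk\"ahler fourfolds of squares $14$, $4$ and $22$. In particular the Hodge structure of a general Debarre--Voisin fourfold, which in \cite{DV} comes from a Fano variety of dimension $20$, already lives on the Fano fourfold $X_{53}$ (Corollary \ref{hk}). None of the six degrees occurs among the $35$ families of Picard rank one and index one collected in \cite{Wa} and \cite{Fr}.

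Our starting point was the list of unobstructed $3$-spheres of Christophersen and Ilten \cite{CI}, who record the invariants which a smoothing of each of the associated Fano Stanley--Reisner fourfolds would have. Their sphere $K_5$ predicts a fourfold of degree $52$. It arises by starring two edges with pentagonal links. By B\"ohm and Papadakis \cite{BP} starring corresponds to Kustin--Miller unprojection, here of a degenerate quintic del Pezzo divisor. Unprojection of del Pezzo surfaces, realized by flops and a contraction, was used by G.~and M.~Kapustka to construct Calabi--Yau threefolds, see \cite{KK} and \cite{Ka}.

We carry out the unprojection one dimension higher than needed, on fivefolds of index two. The result has isolated singularities, so its general hyperplane section is smooth and nothing has to be smoothed. That fivefolds of index two are the place to look for K3 structures is suggested by Kuznetsov's treatment of (c5) in \cite{Kuz}.

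Section \ref{unproj} contains the general construction and Section \ref{periods} the study of its period map. In Section \ref{scrolls} we produce suitable fivefolds by applying the Serre construction to rational scrolls. The six examples and their lattices are worked out in Section \ref{six}.

\section{Preliminaries}
We work over $\CC$. Integral cohomology groups regarded as lattices are taken modulo torsion.

\subsection{Del Pezzo fourfolds}
The smooth del Pezzo fourfolds of degree $d=5$ and $6$ are $G(2,5)\cap\PP^7$ and $\PP^2\times\PP^2$. Such a fourfold $D\subset\PP^{d+2}$ is projectively normal with $\omega_D=\CO(-3)$. Its even Betti numbers are $(1,1,2,1,1)$ and $(1,2,3,2,1)$ respectively. Those of a smooth hyperplane section $B$ are $(1,1,1,1)$ and $(1,2,2,1)$. All cohomology of $D$ and $B$ is of type $(p,p)$.

For $d=5$ the Schubert classes $u_1=\sigma_{1,1}$ and $u_2=\sigma_2-\sigma_{1,1}$ are an orthonormal basis of $H^4(D,\ZZ)$. If $H$ is the hyperplane class, then
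$$H^2=2u_1+u_2,\qquad c_2(D)=4H^2+u_1.$$

\begin{lemma}\label{local}
Let $\Omega_D$ generate $H^0(\omega_D(3))$, let $s$ be a general linear form and put $B=\{s=0\}$. Then $\Omega_D/s^3$ is non-zero in $H^4(D\setminus B,\CC)$.
\end{lemma}
\begin{proof}
Otherwise all its periods vanish for $s$ in an open set. Differentiating with respect to $s$, the same holds for $P\,\Omega_D/s^{3+k}$ whenever $P$ is a form of degree $k$. These are all the algebraic $4$-forms on the affine variety $D\setminus B$, so $H^4(D\setminus B,\CC)=0$. This contradicts $b_4(D)>b_2(B)$.
\end{proof}

\subsection{Semismall maps and Hodge numbers}
A divisor $M$ on a smooth projective $n$-fold $V$ is \emph{lef} if a multiple of it defines a morphism for which the points with $k$-dimensional fiber form a set of dimension at most $n-2k$. In this case
\begin{equation}\label{kan}
H^q(V,\Omega^p_V(M))=0\quad\text{for } p+q>n
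\end{equation}
by \cite{EV}, and the weak and hard Lefschetz theorems hold for $M$ by \cite{dCM}.

Put $\chi_p(V)=(-1)^p\chi(\Omega_V^p)$ and $\chi(V;y)=\sum\chi_p(V)y^p$. The identity of Libgober and Wood \cite{LW} reads
\begin{equation}\label{lw}
\sum_p\chi_p(V)\Big(p-\frac n2\Big)^2=\frac n{12}c_n+\frac16c_1c_{n-1}.
\end{equation}
Suppose $V$ degenerates, with smooth total space, to a transversal union of smooth varieties $V_1$ and $V_2$. Then the double point relation \cite{LP} gives
\begin{equation}\label{dp}
\chi(V;y)=\chi(V_1;y)+\chi(V_2;y)-(1+y)\chi(V_1\cap V_2;y).
\end{equation}
Finally, the usual formulas for the Hodge numbers of blow-ups and projective bundles remain valid with coefficients in a line bundle pulled back from the base, see \cite{RYY}.

\subsection{Lattices}
Let $U$ be the hyperbolic plane and set $\Lambda_\delta=E_8^{\oplus2}\oplus U^{\oplus2}\oplus M_\delta$, where
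$$M_7=\begin{pmatrix}2&1\\1&4\end{pmatrix},\qquad M_8=\begin{pmatrix}2&0\\0&4\end{pmatrix},\qquad M_{11}=\begin{pmatrix}2&1\\1&6\end{pmatrix}.$$
Up to sign these are the primitive lattices of polarized hyperk\"ahler fourfolds of $K3^{[2]}$ type whose square and divisibility are $(14,2)$, $(4,1)$ and $(22,2)$, see \cite{DM}. Write $\mathcal P_\delta$ for the quotient of the period domain of $\Lambda_\delta$ by its orthogonal group. It is a quasi-projective variety of dimension $20$.

\begin{lemma}\label{lattice}
An even lattice of signature $(20,2)$ cannot have determinant $2$. If its determinant is $\delta\in\{7,8,11\}$, it is isomorphic to $\Lambda_\delta$.
\end{lemma}
\begin{proof}
The number of generators of the $2$-part of the discriminant group has the parity of the rank. This excludes determinant $2$ and forces the group $\ZZ/2\times\ZZ/4$ when $\delta=8$. The discriminant form has signature $2$ modulo $8$, which determines it when $\delta$ is prime. For $\delta=8$ it leaves $\langle\frac12\rangle\oplus\langle\frac14\rangle$ and $\langle-\frac12\rangle\oplus\langle\frac34\rangle$, and these are isomorphic. Now apply \cite[Corollary 1.13.3]{Ni}.
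\end{proof}

\section{Fano fourfolds by unprojection}\label{unproj}
Let $Y$ be a smooth projective fivefold with disjoint smooth prime divisors $E_1,\dots,E_m$, $m\ge1$. We call $Y$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] We have $-K_Y=2H$, and $H,E_1,\dots,E_m$ is a basis of $\Pic Y$. Each $h_i=H-E_i$ is base point free, and $H+\sum h_i$ is ample.
\item[(A2)] There are birational morphisms $\pi_i\colon E_i\to D_i$ onto del Pezzo fourfolds of degree $d_i\in\{5,6\}$ with $H|_{E_i}=\pi_i^*\CO(1)$. Each contracts exactly one prime divisor $G_i$, and $S_i=\pi_i(G_i)$ is a surface.
\item[(A3)] We have $h^{p,q}(Y)=0$ for $p\ne q$, and
$$H^0(\Omega^4_Y(H))=H^1(\Omega_Y^4(H))=H^2(\Omega_Y^3(H))=0.$$
\end{itemize}
We write $E$, $D$, $G$, $S$ for the disjoint unions over $i$, and $e$ for the equation of $E$. The maps are $\pi\colon E\to D$ and the inclusion $\iota\colon E\to Y$.

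\begin{lemma}\label{basic}
Let $Y$ be admissible.
\begin{itemize}
\item[(i)] The divisor $H$ is base point free and $H^0(Y,H)\to H^0(D_i,\CO(1))$ is onto. The contraction $f\colon Y\to\bar Y$ given by $H$ is birational with exceptional locus $G$, and it embeds $D$ in $\bar Y$. Moreover $H$ is lef on $Y$ and on $E$.
\item[(ii)] Outside a finite subset of $D$, the map $\pi$ is the blow-up of a smooth surface. We have $E|_E=G-H$.
\item[(iii)] The deformations of $Y$ are unobstructed, and admissibility is an open condition on them.
\end{itemize}
\end{lemma}
\begin{proof}
The divisor $H=h_i+E_i$ is nef because it is nef on $E_i$, and big because $(m+1)H-E$ is ample. By Kawamata--Viehweg vanishing $H^1(Y,h_i)=0$. This gives the surjectivity, hence also freeness. A curve with $H\cdot C=0$ has $h_i\cdot C>0$ for some $i$, so it lies in $E_i$ and is contracted by $\pi_i$. This proves the statements on $f$. Since $G_i$ is an irreducible threefold over a surface, only finitely many fibers have dimension $2$ and none is larger. So $H$ is lef.

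The divisor $-K_{E_i}=(H+h_i)|_{E_i}$ is ample. By \cite[Theorem 4.1]{AW}, $\pi$ is therefore the blow-up of a smooth surface near each one-dimensional fiber. Hence $K_E=G-3H$, and (ii) follows by adjunction.

By \eqref{kan}, $H^2(T_Y)=H^2(\Omega^4_Y(2H))=0$. Line bundles extend to deformations since $H^2(\CO_Y)=0$. So do the $E_i$, since $R\pi_*\CO_E(E)=\CO_D(-1)$ has no cohomology. The vanishing of $H^1(Y,h_i)$ makes (A1) open, and (A3) is open by semicontinuity. As $H^1(E,kH)=0$ for $k\ge0$, the maps $\pi_i$ deform to birational maps onto del Pezzo fourfolds of the same degree. Their relative Picard rank is still one. The exceptional class $K_E+3H$ still has non-zero product with $H^2$, so (A2) is open.
\end{proof}

Let $\bar Y^\circ$ be the complement in $\bar Y$ of the finite set in (ii). We use the same superscript for the parts of other varieties lying over $\bar Y^\circ$. The normal bundle of $G^\circ$ in $Y$ is $\CO(-1)^{\oplus2}$ on the fibers of the $\PP^1$-bundle $G^\circ\to S^\circ$. Thus $Y^\circ$ has a \emph{standard flop}, obtained by blowing up $G^\circ$ and contracting the other ruling of the exceptional $\PP^1\times\PP^1$-bundle.

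\begin{lemma}\label{flop}
There is a small projective morphism $\hat Y\to\bar Y$, with $\hat Y$ normal, such that $\hat Y^\circ$ is the standard flop of $Y^\circ$ and $\dim(\hat Y\setminus\hat Y^\circ)\le1$. The strict transform of $E$ is a relatively ample Cartier divisor, isomorphic to $D$, with normal bundle $\CO_D(-1)$. The singular locus of $\hat Y$ is finite and disjoint from $D$.
\end{lemma}
\begin{proof}
Let $\R=\bigoplus_{k\ge0}f_*\CO_Y(kE)$. For $k\ge1$, the part of $\R/e\R$ of degree $k$ embeds in $f_*\CO_E(kE)=\CO_D(-k)$. This embedding is onto for $k=1$ since $R^1f_*\CO_Y=0$, and hence for all $k$. So $\R$ is locally generated by $e$ and one more element of degree one.

Put $\hat Y=\Proj\R$. As $\R$ is the section algebra of a Weil divisor on $\bar Y$, this is a normal small modification. Each fiber is a point or a $\PP^1$. The Cartier divisor $\{e=0\}$ is $\Proj(\R/e\R)=D$, with normal bundle $\CO_D(-1)$. In particular $\hat Y$ is smooth along $D$.

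The strict transform of $E$ is relatively ample on the standard flop, so the latter is $\hat Y^\circ$. The singular locus is thus contained in finitely many fibers. Each of these is irreducible and meets $D$, so the singular locus is finite.
\end{proof}

Set $L=H+D$ on $\hat Y$. It is trivial on $D$. Since $H^1(Y,H)=0$, we have
\begin{equation}\label{sections}
H^0(\hat Y,L)=H^0(Y,H+E)=e\cdot H^0(Y,H)\oplus\CC v_1\oplus\dots\oplus\CC v_m,
\end{equation}
where $v_i$ vanishes nowhere on $D_i$ and identically on the other $D_j$. Hence $L$ is base point free. As $D$ is relatively ample, $L$ is positive on every curve not contained in $D$. It therefore defines a morphism $\hat Y\to W$ which contracts each $D_i$ to a point and is an isomorphism elsewhere. The fivefold $W$ is the unprojection of $D\subset\bar Y$. From now on $X$ denotes a general member of $|L|$.

\begin{proposition}\label{fano}
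The variety $X$ is a smooth Fano fourfold with $\Pic X=\ZZ K_X$ and $b_3(X)=0$. It has
$$(-K_X)^4=H^5+\sum d_i,\qquad h^0(-K_X)=h^0(Y,H)+m-1.$$
\end{proposition}
\begin{proof}
By Bertini's theorem $X$ is smooth and avoids $D$ and the singular points. Thus $-K_X=(2H-L)|_X=L|_X$ is ample. The formulas follow from \eqref{sections} and $L^5-H^5=D\cdot H^4$.

Let $\Sigma\subset W$ consist of the singular points and the images of the $D_i$, and put $W'=W\setminus\Sigma$. By duality $H^j(W',X;\ZZ)\cong H_{10-j}(W\setminus X,\Sigma;\ZZ)$. This vanishes for $j\le4$, since $W\setminus X$ is affine of dimension $5$ and $\Sigma$ is finite. So $H^j(X,\ZZ)=H^j(W',\ZZ)$ for $j\le3$.

Now $Y\setminus E$ is open in $W'$, with complement of codimension at least $2$. It follows that $H^2(X,\ZZ)=H^2(Y\setminus E,\ZZ)=\ZZ H$, and that there are injections
$$H^3(X,\QQ)\hookrightarrow H^3(Y\setminus E,\QQ)\hookrightarrow H^2(E,\QQ)(-1).$$
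The first group has weight $3$ and the last has weight $4$, so $b_3(X)=0$.
\end{proof}

We compute the remaining Hodge numbers by comparing $X$ with a general $X_0\in|H|$ on $Y$.

\begin{lemma}\label{xzero}
The space $H^{3,1}(X_0)$ is spanned by one non-zero class $\omega$, and $h^{2,2}(X_0)=b_4(Y)+20-m$. Contraction with $\omega$ is a map $H^1(T_{X_0})\to H^{2,2}(X_0)$ of rank at least $20-m$.
\end{lemma}
\begin{proof}
We have $K_{X_0}=-H$ and exact sequences
\begin{equation}\label{conormal}
0\to\Omega^{p-1}_{X_0}\to\Omega^p_Y(H)|_{X_0}\to\Omega^p_{X_0}(H)\to0.
\end{equation}
For $p=4$ the middle term has no $H^0$ or $H^1$ by (A3), and the last term is $\CO_{X_0}$. So $H^1(\Omega^3_{X_0})=H^1(T_{X_0}(-H))$ is one-dimensional, spanned by the class $\omega$ of the normal sequence.

Write $b=b_4(Y)$ and $\rho=m+1$. By weak Lefschetz $\chi_1(X_0)=\rho+1$. Formula \eqref{lw} for $Y$ and for $X_0$ gives
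$$H\cdot c_4(Y)=35+11\rho-b,\qquad 2c_4(X_0)+c_1c_3(X_0)=48+12(\rho+1).$$
Since $H\cdot c_4(Y)=c_4(X_0)+c_1c_3(X_0)$, we get $c_4(X_0)=25+\rho+b$. Hence $h^{2,2}(X_0)=b+21-\rho$.

Under $T_{X_0}=\Omega^3_{X_0}(H)$, contraction with $\omega$ is up to sign the connecting map of \eqref{conormal} for $p=3$. Its cokernel embeds in $H^2(\Omega^3_Y(H)|_{X_0})$. By (A3) this embeds in $H^3(\Omega^3_Y)$, which has dimension $b$.
\end{proof}

For $x\in H^4(Y,\ZZ)$ put $\varphi(x)=\pi_*(x|_E)\in H^4(D,\ZZ)$, and define
$$\beta(x,y)=x\cdot y\cdot H+\varphi(x)\cdot\varphi(y).$$
Let $A(Y)$ be the quotient of $H^4(Y,\ZZ)$ by the radical of $\beta$. This lattice does not change under deformations of $Y$.

\begin{proposition}\label{hodge}
We have $h^{3,1}(X)=1$ and $h^{2,2}(X)=b_4(Y)-b_2(D)+20$. The lattice $A(Y)$ embeds isometrically in $H^4(X,\ZZ)\cap H^{2,2}(X)$.
\end{proposition}
\begin{proof}
The strict transform $\hat X_0\subset\hat Y^\circ$ of $X_0$ is its standard flop over a smooth curve, so it has the same $\chi(\,\cdot\,;y)$. It meets $D_i$ transversally in a hyperplane section $B_i$. The pencil spanned by $X$ and $\hat X_0+D$ has smooth total space near the latter member, so \eqref{dp} applies. The term $\chi(D_i;y)-(1+y)\chi(B_i;y)$ equals $-y-y^3$ if $d_i=5$, and $-y-y^2-y^3$ if $d_i=6$. Lemma \ref{xzero} now gives $\chi_1(X)=2$ and $\chi_2(X)=b_4(Y)-b_2(D)+20$. Since $b_2(X)=1$ and $b_3(X)=0$, the Hodge numbers follow.

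Let $Y^\circ\xleftarrow{p}V\xrightarrow{q}\hat Y^\circ$ resolve the flop, and let $j$ be the inclusion of the exceptional divisor. For $x\in H^4(Y,\ZZ)$ set $\hat x=q_*p^*x$. This extends uniquely to the smooth locus of $\hat Y$, because $\hat Y\setminus\hat Y^\circ$ has codimension at least $4$. The blow-up formula for $q$ and base change over $S^\circ$ show that
$$p^*x=q^*\hat x+j_*z,$$
where $z$ is pulled back from $H^2(S^\circ)$.

Restricting to the strict transform of $E$ and pushing forward to $D$ gives $\hat x|_D=\varphi(x)$. Over $X_0$ the class $j_*z$ is a combination of fibers $\PP^1\times\PP^1$, and these are orthogonal to the images of both $p^*$ and $q^*$. Therefore $\hat x\cdot\hat y\cdot\hat X_0=x\cdot y\cdot X_0$. As $X$ is homologous to $\hat X_0+D$ in the smooth locus of $\hat Y$, we obtain $\hat x\cdot\hat y\cdot X=\beta(x,y)$.

The map $x\mapsto\hat x|_X$ respects Hodge structures, so its image has type $(2,2)$. Since $b_2(X)=1$, the intersection form is positive definite on real $(2,2)$-classes. The kernel is thus the radical of $\beta$.
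\end{proof}

\section{The period map}\label{periods}
By Lemma \ref{basic}, an admissible $Y$ lies in an algebraic family $Y_t$ of admissible fivefolds with smooth irreducible base and surjective Kodaira--Spencer maps. (Take an \'etale neighborhood of $Y$ in a Hilbert scheme.) Over a dense open subset of the base the $\hat Y_t$ form a family as well. The general pairs $(t,s)$ with $s\in H^0(\hat Y_t,L)$ then parametrize an irreducible family $\mathcal F(Y)$ of Fano fourfolds $X=\{s=0\}$.

\begin{theorem}\label{period}
The period map of $\mathcal F(Y)$ has generic rank at least $20$. Suppose that $A(Y)$ has rank at least $b_4(Y)-b_2(D)$. Then equality holds in both places, and the transcendental lattice $\Lambda\subset H^4(X,\ZZ)$ of a very general member is even of signature $(20,2)$. Moreover $\det A(Y)=k^2\det\Lambda$ for an integer $k$.
\end{theorem}

The method is to differentiate the periods at a reducible member $\hat X_0+D$. There $X_0$ supplies $20-m$ directions, and each $D_i$ supplies one more.

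\begin{proof}
Write $s=es_0+\sum a_iv_i$ as in \eqref{sections}. Let $\Omega$ generate $H^0(K_{Y_t}+2H)$, depending holomorphically on $t$. The rational $5$-form
$$\eta=e^2\Omega/s^2$$
has a double pole along $X$, so $\Res\eta\in F^3H^4(X)=H^{3,1}(X)$. Fix a point $P=(t,s_0,a=0)$ with $t$ and $s_0$ general. We shall find $21$ periods of $\Res\eta$ which are holomorphic near $P$ and have independent differentials there.

\vspace{1ex}\noindent{\bf Step 1: Cycles on $X_0$.} Let $V\subset H^4(X_0,\QQ)$ be the kernel of the Gysin map to $H^6(Y,\QQ)$. By hard Lefschetz the intersection form on $V$ is non-degenerate. If $\gamma$ is Poincar\'e dual to an element of $V$, then $\gamma\cap E$ vanishes in $H_2(X_0\cap E)=H_2(E)$. So $\gamma$ is represented by a cycle in $X_0\setminus E$. This cycle persists on the nearby divisors $\{s=0\}$. The period of $\Res\eta$ over it is the integral of $\eta$ over a tube, and is holomorphic near $P$.

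For $a=0$ we have $\eta=\Omega/s_0^2$, whose residue on $X_0$ is a non-zero multiple of the extension class $\omega$. It lies in $V_\CC$, and so do its derivatives. Varying $t$ and $s_0$ gives all first order deformations of the pair $(Y,X_0)$. These surject onto $H^1(T_{X_0})$, since $H^2(T_Y(-H))=H^2(\Omega^4_Y(H))=0$ by \eqref{kan}. Rescaling $s_0$ rescales $\Res\eta$. By Lemma \ref{xzero}, there are therefore $21-m$ such periods whose differentials at $P$ are independent along $\{a=0\}$.

\vspace{1ex}\noindent{\bf Step 2: Cycles on $D_i$.} By Lemmas \ref{local} and \ref{basic} there is a $4$-cycle $w$ in $D_i\setminus B_i$ with $\int_w\Omega_{D_i}/s_0^3\ne0$. For small $a$, the function $z=s/v_i-a_i$ is an equation of $D_i$ in a neighborhood of $w$ in $\hat Y$. The nearby level sets of $z$ carry deformations $w_z$ of $w$, and $X$ is the level set $z=-a_i$. We may write
$$\eta=\frac{z^2\,dz\wedge\theta}{(z+a_i)^2},$$
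where $\theta$ is a holomorphic $4$-form on the level sets. The function $g(z)=\int_{w_z}\theta$ is holomorphic in $z$ and in the parameters. At $P$, the form $\theta$ restricts to an algebraic volume form on $D_i\setminus B_i$. It is thus a non-zero multiple of $\Omega_{D_i}/s_0^3$, and $g(0)\ne0$. The period of $\Res\eta$ over $w_{-a_i}$ is
$$\Res_{z=-a_i}\frac{z^2g(z)\,dz}{(z+a_i)^2}=-2a_i\,g(-a_i)+a_i^2\,g'(-a_i).$$
Its differential at $P$ is $-2g(0)\,da_i$. Together with Step 1 this gives $21$ independent differentials. They remain independent at nearby points where $X$ is smooth. After projectivizing, the period map has rank at least $20$.

\vspace{1ex}\noindent{\bf Step 3: The lattice.} The periods lie on a smooth quadric in $\PP(\Lambda_\CC)$, so $\Lambda$ has rank at least $22$. By Proposition \ref{hodge}, $\Lambda$ is orthogonal to $A(Y)$, which by assumption has rank at least $b_4(X)-22$. So all these inequalities are equalities, and $\Lambda=A(Y)^\perp$. Since $H^4(X,\ZZ)$ is unimodular, $\det\Lambda$ is the determinant of the saturation of $A(Y)$. The signature is $(20,2)$ by the Hodge--Riemann relations. Finally, Wu's formula gives $x^2\equiv x\cdot(c_1^2+c_2)=0$ modulo $2$ for $x\in\Lambda$.
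\end{proof}

\section{Admissible fivefolds via scrolls}\label{scrolls}
Let $T$ be a smooth Fano fourfold with $h^{p,q}(T)=0$ for $p\ne q$. Assume that $\Pic T$ is generated by a very ample $h$, and that $-K_T=rh$ with $r\ge2$. Let $Z\subset T$ be either a smooth rational normal surface scroll $Z_1$, or a union $Z_1\cup Z_2$ of two such scrolls meeting transversally in $\nu$ points, which we call the nodes. A smooth quadric surface counts as a scroll. Let $\sigma\colon E\to T$ be the blow-up of $Z$, with exceptional divisor $J=\sum J_k$. It is smooth. We assume:
\begin{itemize}
\item[$(*)$] There is a birational morphism $\pi\colon E\to D$ with $\pi^*\CO(1)=(r-1)h-J$, where $D$ is the del Pezzo fourfold of degree $d=5$ if $Z$ is irreducible, and of degree $d=6$ otherwise.
\end{itemize}

Let $\ell$ denote the class of a ruling on $Z_k$. Then $K_{Z_k}+2h=(\deg Z_k-2)\ell$. Thus a general section of
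$$\mathcal Ext^1(I_Z(r-1),\CO_T(1))=\bigoplus_k\omega_{Z_k}(2)$$
vanishes along a union $\Gamma$ of $\gamma=\sum(\deg Z_k-2)$ disjoint lines, which avoid the nodes. Since $H^2(T,\omega_T(2))=0$, this section comes from an extension
$$0\to\CO_T(1)\to\G\to I_Z(r-1)\to0.$$
Let $\psi\colon Y\to T$ be the component of $\Proj\Sym\G$ which dominates $T$, and let $H$ be its tautological class.

\begin{lemma}\label{model}
The fivefold $Y$ is smooth, and the map $\CO_T(1)\to\G$ defines a divisor in $|H-h|$ isomorphic to $E$. The map $\psi$ is a $\PP^1$-bundle away from $\Gamma$ and the nodes. The preimages of the lines of $\Gamma$ are $\PP^2$-bundles $R_j$, and those of the nodes are smooth quadric threefolds $Q_l$. All of these are transversal to $E$. The blow-up of $Y$ along the $R_j$ and $Q_l$ is a $\PP^1$-bundle over the blow-up of $T$ along $\Gamma$ and the nodes.
\end{lemma}
\begin{proof}
We use analytic coordinates on $T$ and a local generator $t$ of $\CO_T(1)$. Near a smooth point of $Z=\{x_1=x_2=0\}$, the sheaf $\G$ has generators $t,g_1,g_2$ and one relation
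$$x_1g_2-x_2g_1=zt.$$
Here $z$ is a unit off $\Gamma$ and a third coordinate along $\Gamma$. All statements can be read off from this equation.

Near a node, choose coordinates $x=(x_1,x_2)$ and $y=(y_1,y_2)$ with $Z_1=\{x=0\}$ and $Z_2=\{y=0\}$. The extension class is a unit on both branches, and we normalize it by rescaling $x_1$ and $y_1$. Then $\G$ is generated by $t$ and the entries of a $2\times2$ matrix $g$, which lift the products $\pm x_iy_j$. The relations are
$$gx=ty,\qquad\adj(g)\,y=tx.$$
On $Y$ they imply $\det g=t^2$. For each point $(g:t)$ of this smooth quadric $Q$, they define a plane in the $(x,y)$-space. So $Y$ is locally a rank two vector bundle over $Q$, with zero section $Q_l$. The divisor $t=0$ is the blow-up of $Z$. The points of $Q$ whose plane contains a given non-zero vector form a line, which gives the last statement.
\end{proof}

\begin{proposition}\label{serre}
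The fivefold $Y$ is admissible with $m=1$. We have
\begin{gather*}
H^5=(r^2-r+1)\deg T-\deg Z+3d,\qquad h^0(Y,H)=h^0(T,h)+d+3,\\
b_4(Y)=b_4(T)+1+\gamma+\nu.
\end{gather*}
\end{proposition}
\begin{proof}
Outside codimension two, $Y$ is the projectivization of a rank two bundle with determinant $-K_T$. So $-K_Y=2H$, and $H,h$ is a basis of $\Pic Y$. By $(*)$ the divisor $H=h+E$ is nef. It is also $\psi$-ample, so $H+h$ is ample. This proves (A1).

Comparing Picard ranks, $\pi$ contracts exactly one prime divisor $G$. The class $K_E-\pi^*K_D=2H-h=(2r-3)h-2J$ is primitive. Hence $G=2H-h$ has discrepancy one, and its center is a surface. This proves (A2). Parts (i) and (ii) of Lemma \ref{basic} did not use (A3), so they are now available, and they give $h^0(Y,H)$. Next, $H^5=H^5-h^5$ is the sum of the numbers $H^ih^{4-i}$ on $E$. These are
$$\deg T,\quad(r-1)\deg T,\quad(r-1)^2\deg T-\deg Z,\quad2d,\quad d.$$

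For a line bundle $M$ on $T$, write $h_M^{p,q}=h^q(\Omega^p\otimes M)$. By Lemma \ref{model} and the blow-up formulas,
\begin{align*}
h_M^{p,q}(Y)&=h_M^{p,q}(T)+h_M^{p-1,q-1}(T)+h_M^{p-2,q-2}(\Gamma)+\nu\,[\,p=q\in\{2,3\}\,],\\
h_M^{p,q}(E)&=h_M^{p,q}(T)+\sum_kh_M^{p-1,q-1}(Z_k)+\nu\,[\,p=q=2\,].
\end{align*}
A bracket is $1$ if the condition in it holds and $0$ otherwise. Taking $M=\CO_T$ gives $b_4(Y)$ and the first part of (A3).

A section of $\Omega_Y^4(H)=T_Y(-H)$ is tangent to the general fiber of $\psi$. It is therefore a section of $H-rh=E-(r-1)h$. As $h^0(Y,E)=1$, it is zero.

Now let $(p,q)$ be $(4,1)$ or $(3,2)$, and take $M=\CO_T(h)$. There are exact sequences
\begin{gather*}
0\to\Omega^p_Y(\log E)(h)\to\Omega_Y^p(H)\to\Omega^p_E(H)\to0,\\
0\to\Omega_Y^p(h)\to\Omega^p_Y(\log E)(h)\to\Omega_E^{p-1}(h)\to0.
\end{gather*}
By \eqref{kan}, $H^q(\Omega_E^p(H))=0$. It thus suffices to show that, of the Gysin maps
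$$\iota_*\colon H^{q-1}(\Omega_E^{p-1}(h))\to H^q(\Omega^p_Y(h)),\qquad\iota_*\colon H^{q}(\Omega_E^{p-1}(h))\to H^{q+1}(\Omega^p_Y(h)),$$
the first is surjective and the second is injective. Since $\psi_*\iota_*\sigma^*$ is the identity, both are injective on classes from $T$. We have $h_M^{p,q}(T)=0$ and $H^0(\Omega^1_\Gamma(1))=0$. So the target of the first map has dimension $h_M^{p-1,q-1}(T)$, and that map is onto.

The scrolls contribute nothing to the source of the second map. Indeed $H^0(\omega_{Z_k}(1))=0$. Also $\Omega^1_{Z_k}(1)$ is an extension of a line bundle of degree $-1$ on the rulings by $\CO(h-2\ell)$, and neither has an $H^1$. So the source is spanned by classes from $T$ and, if $(p,q)=(3,2)$, by the classes of the surfaces $Q_l\cap E$. These surfaces are disjoint and have self-intersection $1$, while classes from $T$ restrict to zero on them. By transversality, $(\iota_*\xi)|_{Q_l}$ has the same degree as $\xi|_{Q_l\cap E}$. An element $\xi$ of the kernel therefore comes from $T$, and so is zero.
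\end{proof}

To compute $A(Y)$, let $N\subset H^4(Y,\ZZ)$ be spanned by $\psi^*H^4(T,\ZZ)$, the $R_j$ and the $Q_l$. Give it the form $\langle x,y\rangle=x\cdot y\cdot H$, and let $A'$ be its image in $A(Y)$.

\begin{lemma}\label{N}
The lattice $N$ is the orthogonal sum of $H^4(T,\ZZ)$ and the unit vectors $R_j$, $Q_l$. In particular it is unimodular of rank $b_4(Y)-1$.

Suppose that $A'$ has rank $b_4(Y)-b_2(D)$, that no $Z_k$ is a quadric, and that $\sigma_*\pi^*\Pic D\subset2\ZZ h$. Then $A'\ne A(Y)$.
\end{lemma}
\begin{proof}
Orthogonality is clear. We use $H=h+E$. First, $Q_l^2h=0$ and $Q_l^2E=1$. The normal bundle of $R_j$ restricts to $\Omega_{\PP^2}(1)$ on its planes, so $R_j^2h=1$. Finally $R_j^2E=0$, since $R_j\cap E$ is the preimage of a ruling and can be moved off itself.

For $c\in H^2(D,\QQ)$ we have $\varphi(\iota_*\pi^*c)=-cH$. It follows that $\iota_*\pi^*c$ lies in the radical of $\beta$. Choose a plane over a point of $\Gamma$ in each $Z_k$. The degrees of $\iota_*\pi^*c$ on these planes are the coordinates of $c$ in the standard basis of $\Pic D$. By the rank assumption, the radical in $H^4(Y,\ZZ)$ is therefore $\iota_*\pi^*\Pic D$. The map $\psi_*\colon H^4(Y,\ZZ)\to H^2(T,\ZZ)$ kills $N$ and sends the radical into $2\ZZ h$. Since $\psi_*(Hh)=h$, the class of $Hh$ is not in $A'$.
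\end{proof}

\section{The six families}\label{six}
\begin{theorem}\label{main}
For each row of the table in the Introduction there is an irreducible family of smooth Fano fourfolds $X$ with the listed invariants and with
$$\Pic X=\ZZ K_X,\qquad b_3(X)=0,\qquad h^{3,1}(X)=1.$$
The transcendental lattice of its very general member is $\Lambda_\delta$, and its period map to $\mathcal P_\delta$ is dominant.
\end{theorem}

\begin{proof}
We exhibit an admissible $Y$ in each case and take the family $\mathcal F(Y)$. The invariants then follow from Propositions \ref{fano} and \ref{hodge} and the following data. Except for $X_{52}$, these are given by Proposition \ref{serre}.
\begin{center}
\begin{tabular}{|l|c|c|c|c|c|c|c|c|c|}\hline
 & $r$ & $\deg T$ & $b_4(T)$ & $\gamma$ & $\nu$ & $d_i$ & $H^5$ & $h^0(H)$ & $b_4(Y)$\\ \hline
$X_{39}$ & 5 & 1 & 1 & 2 & 9 & 6 & 33 & 14 & 13\\
$X_{43}$ & 3 & 4 & 8 & 3 & 0 & 5 & 38 & 15 & 12\\
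$X_{48}$ & 3 & 4 & 8 & 0 & 1 & 6 & 42 & 16 & 10\\
$X_{52}$ & & & & & & 5, 5 & 42 & 16 & 10\\
$X_{53}$ & 3 & 5 & 2 & 2 & 2 & 6 & 47 & 17 & 7\\
$X_{71}$ & 2 & 18 & 2 & 1 & 0 & 5 & 66 & 21 & 4\\ \hline
\end{tabular}
\end{center}
We shall find a sublattice of $A(Y)$ of rank $b_4(Y)-b_2(D)$ which either has determinant $\delta$, or is proper and has determinant $4\delta$. By Theorem \ref{period} and Lemma \ref{lattice} this is enough.

\vspace{1ex}\noindent{\bf Cases $X_{39}$, $X_{48}$ and $X_{53}$: two scrolls.} Put $\lambda=(r-1)/2$. We choose $T$ and $Z$ as follows.
\begin{itemize}
\item For $X_{39}$ take two general cubic scrolls in $\PP^4$.
\item For $X_{48}$ take subspaces $P_1,P_2\cong\PP^3$ of $\PP^6$ meeting in a point. Let $T$ be cut out by a general quadric through $P_1$ and a general quadric through $P_2$, and put $Z_k=T\cap P_k$. The vertex of either quadric does not lie on the other, and the $Z_k$ are smooth. So $T$ is smooth along $Z$, and elsewhere by Bertini's theorem. The normal bundle of $Z_k$ is the kernel of $\CO(1)^{\oplus3}\to\CO(2)$, so $Z_k^2=2$.
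\item For $X_{53}$ take $T=G(2,5)\cap\PP^7$, and let $Z_k$ be the locus of $2$-spaces meeting a general $2$-space $L_k\subset\CC^5$ non-trivially. This is a linear section of the cone over $\PP^1\times\PP^2$, hence a cubic scroll. Its class is $u_1+u_2$. Smoothness and transversality follow from Kleiman's theorem.
\end{itemize}
Each $Z_k$ is cut out by three forms of degree $\lambda$. So $a=\lambda h-J_1$ and $b=\lambda h-J_2$ define a morphism $E\to\PP^2\times\PP^2$. Its degree is $a^2b^2=(\lambda^2h^2-Z_1)(\lambda^2h^2-Z_2)$, which is $1$ in all three cases. Thus $(*)$ holds.

Let $\alpha_1,\alpha_2,\mu\in N$ represent the functionals $x\mapsto x|_E\cdot c$ for $c=a^2,b^2,ab$. On $Q_l\cap E$ these three classes have degrees $0,0,1$. On the preimage of a ruling of $Z_1$ they have degrees $2\lambda-(r-2)=1$, $0$ and $\lambda$. Let $R_k$ be the component over $\Gamma\cap Z_k$, with $R_k=0$ for a quadric. Then
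$$\alpha_k=\lambda^2h^2-Z_k+R_k,\qquad\mu=\lambda^2h^2+\lambda(R_1+R_2)+\sum Q_l,$$
and on $N$ we have
$$\beta(x,y)=\langle x,y\rangle+\langle x,\alpha_1\rangle\langle y,\alpha_2\rangle+\langle x,\alpha_2\rangle\langle y,\alpha_1\rangle+\langle x,\mu\rangle\langle y,\mu\rangle.$$
In all three cases $\langle\alpha_k,\alpha_k\rangle=2$ and $\langle\alpha_1,\alpha_2\rangle=1$. The pair $(\tau,\kappa)=(\langle\alpha_k,\mu\rangle,\langle\mu,\mu\rangle)$ is $(6,33)$, $(2,5)$ and $(3,9)$ respectively.

It follows that $\alpha_1-\alpha_2$ lies in the radical of $\beta$. The projection of $N$ to its orthogonal complement has determinant $\frac12$ for $\langle\,,\rangle$. Put $\alpha=(\alpha_1+\alpha_2)/2$. On this complement
$$\beta(x,y)=\langle x,y\rangle+2\langle x,\alpha\rangle\langle y,\alpha\rangle+\langle x,\mu\rangle\langle y,\mu\rangle.$$
Hence $A'$ has rank $b_4(Y)-2$ and determinant
$$\frac12\det\begin{pmatrix}4&2\tau\\\tau&1+\kappa\end{pmatrix}=2+2\kappa-\tau^2.$$
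This is $32$, $8$ and $11$ respectively. For $X_{39}$ we have $\lambda=2$, so $A'\ne A(Y)$ by Lemma \ref{N}.

\vspace{1ex}\noindent{\bf Cases $X_{43}$ and $X_{71}$: one scroll.} For $x\in H^4(E)$, let $x_Z\in H^2(Z)$ be the push-forward of $x|_J$. Then $x\cdot y=\sigma_*x\cdot\sigma_*y-x_Z\cdot y_Z$. Put $z_i=(\pi^*u_i)_Z$. We have
$$2z_1+z_2=(H^2)_Z=c_1(N_{Z/T}^\vee(r-1))=rh-\gamma\ell.$$
The functional $x\mapsto\varphi(x)\cdot u_i$ on $N$ is represented by $\epsilon_i=\sigma_*\pi^*u_i+(z_i\cdot\ell)\sum R_j$. Since $u_1,u_2$ is orthonormal, the determinant of $\beta$ on $N$ equals that of the $2\times2$ matrix
\begin{equation}\label{gram}
I+\big(\langle\epsilon_i,\epsilon_j\rangle\big)=2I+\big(z_i\cdot z_j+\gamma\,(z_i\cdot\ell)(z_j\cdot\ell)\big).
\end{equation}

For $X_{43}$, let $\omega_1,\omega_2$ be the skew forms on $\CC^5$ which define $D\subset G(2,5)$. The equations $\omega_1(x,y)=\omega_2(x,y)=0$ define a sevenfold in $\PP(\CC^5\oplus\CC^5)$ whose singular locus is a surface. Its section $T$ by a general $\PP^6$ is a smooth intersection of two quadrics. The equations $x\wedge y=0$ cut out the quintic scroll $Z=(\PP^1\times\PP^4)\cap\PP^6$. They define a morphism $E\to D$. It is birational, since for general $U\in D$ the space $\PP(U\oplus U)$ meets $\PP^6$ in one point. So $(*)$ holds.

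Along $J$ the tautological bundle of $D$ contains the pull-back of $\CO_{\PP^4}(-1)$, which has class $\ell-h$. Hence $\pi^*u_1|_J=(h-\ell)(H-h+\ell)$, and $z_1=z_2=h-\ell$. The matrix \eqref{gram} is $\left(\begin{smallmatrix}8&6\\6&8\end{smallmatrix}\right)$, of determinant $28$. By Lemma \ref{N}, $A'\ne A(Y)$.

For $X_{71}$, let $T\subset\PP^{12}$ be a general Mukai fourfold of degree $18$. It contains smooth cubic scrolls, see \cite{KR} and \cite{PZ}; let $Z$ be one. By \cite[Proposition 3.1]{PZ}, projection from the span of $Z$ identifies $E$ with the blow-up of the quintic del Pezzo fourfold along a smooth quintic scroll $S$. This gives $(*)$, and also the Hodge numbers of $T$.

The two descriptions of $E$ and \cite[Example 15.4.3]{Fu} yield
$$\sigma^*(c_2(T)+[Z])-2hJ=c_2(E)=\pi^*(c_2(D)+[S])-3H(2H-h).$$
Since $\deg S=5$, we have $[S]=(1-2k)H^2+5ku_1$ for an integer $k$. Applying $x\mapsto x_Z$ gives
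$$(1+5k)z_1=(1+4k)h-(1+2k)\ell.$$
The right hand side is primitive, so $k=0$. Thus $z_1=h-\ell$ and $z_2=\ell$. The matrix \eqref{gram} is $\left(\begin{smallmatrix}4&1\\1&2\end{smallmatrix}\right)$, of determinant $7$.

\vspace{1ex}\noindent{\bf Case $X_{52}$: two quintic divisors.} Let $D_1\subset G(2,5)$ and $D_2\subset G(3,5)$ be general linear sections of codimension two, and put
$$F=\{(U_2,U_3)\in D_1\times D_2: U_2\subset U_3\}.$$
This is a smooth fourfold with $-K_F=H_1+H_2$, where the $H_i$ are the Pl\"ucker classes. The equations of $D_2$ form a pencil of bivectors $\omega\in\bigwedge^2\CC^5$, all of rank $4$. They define a map $\CO^{\oplus2}\to\bigwedge^2\mathcal Q$ on $D_1$, where $\mathcal Q$ is the quotient bundle. The projection $\pi_1\colon F\to D_1$ is the blow-up of its degeneracy locus. This is a smooth surface $S_1$ of class $c_2(\bigwedge^2\mathcal Q)=3u_1+2u_2$.

A point $U_2$ lies on $S_1$ if and only if $U_2\wedge\omega=0$ for some $\omega$ in the pencil, and then $\omega$ is unique and its support contains $U_2$. The supports form a rank four bundle $\mathcal V$ of degree $-2$ on $\PP^1$. The product with $\omega$ and the two equations of $D_1$ give a surjection $\bigwedge^2\mathcal V\to\CO(-1)\oplus\CO^{\oplus2}$. Its kernel has rank $3$ and degree $-5$. The surface $S_1$ is the conic bundle defined on this kernel by the Pl\"ucker quadric, which takes values in $\CO(-2)$. It has $10-6=4$ singular fibers. So $S_1$ is rational with $b_2=6$, and $b_4(F)=8$. The same description applies to $\pi_2\colon F\to D_2$.

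Let $Y=\Proj_F\Sym(\CO(H_1)\oplus\CO(H_2))$, with tautological class $H$. Let $E_1,E_2\cong F$ be the two disjoint sections with $H|_{E_i}=H_i$. Then $H-E_1=H_2$ and $H-E_2=H_1$, so (A1) and (A2) hold. Moreover
$$H^q(Y,\Omega^p_Y(H))=H^q(F,\Omega_F^p(H_1))\oplus H^q(F,\Omega_F^p(H_2)).$$
This vanishes for $p+q=5$ by \eqref{kan}, and for $(p,q)=(4,0)$ because $K_F=-H_1-H_2$. Thus $Y$ is admissible. It has $b_4(Y)=10$, $h^0(H)=16$ and
$$H^5=\sum H_1^iH_2^{4-i}=5+10+12+10+5=42.$$

On the unimodular lattice $H^4(F,\ZZ)\subset H^4(Y,\ZZ)$, which has the required rank $8$, we have
$$\beta(x,y)=x\cdot y+\pi_{1*}x\cdot\pi_{1*}y+\pi_{2*}x\cdot\pi_{2*}y.$$
Identify $G(3,5)$ with the dual $G(2,5)$, and let $C$ be the symmetric matrix $(\pi_1^*u_i\cdot\pi_2^*u_j)$. The flags with $U_2$ in a given hyperplane and $U_3$ containing a given vector outside it form a quadric $G(2,4)$. So $C_{11}=2$. Also
$$\pi_{1*}(H_2^2)=4H_1^2-[S_1]=5u_1+2u_2.$$
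Hence $C=\left(\begin{smallmatrix}2&1\\1&0\end{smallmatrix}\right)$. Up to sign, the determinant of $\beta$ on $H^4(F,\ZZ)$ is
$$\det\begin{pmatrix}2I&C\\C&2I\end{pmatrix}=\det(2I+C)\det(2I-C)=-7.$$
This completes the proof.
\end{proof}

\begin{corollary}\label{hk}
Let $M$ be a general polarized hyperk\"ahler fourfold of $K3^{[2]}$ type whose square and divisibility are $(4,1)$, $(14,2)$ or $(22,2)$. Up to sign and Tate twist, $H^2(M,\ZZ)_{\mathrm{prim}}$ is Hodge isometric to a primitive sublattice of $H^4(X,\ZZ)$ containing $H^{3,1}(X)$ in its complexification, for a smooth Fano fourfold $X$ of Picard rank one. One may take $X$ in any of the families with $\delta=8$, $7$ or $11$ respectively.
\end{corollary}
\begin{proof}
The period maps of Theorem \ref{main} are algebraic by Borel's theorem, so their images contain Zariski open subsets of $\mathcal P_\delta$. The period map of the polarized fourfolds $M$ is dominant as well.
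\end{proof}

Our last result, unlike the others, depends on the theory of Hodge atoms in the preprint \cite{KKPY}. We use three statements from it. The cohomology of a smooth projective variety is, as a representation of the Hodge group over $\bar\QQ$, the sum of the representations attached to its atoms. A surface with $p_g>0$ has one atom carrying the whole cohomology of its minimal model, and otherwise only atoms of points. Every atom of a rational fourfold is an atom of a variety of dimension at most two. That such an argument needs no computation of quantum cohomology was observed in \cite{BFGMP}.

\begin{corollary}
Granting these statements, the very general member of each of the six families is irrational.
\end{corollary}
\begin{proof}
By Theorem \ref{main} the Hodge group acts on $\Lambda_\delta$ through the full special orthogonal group. So one atom of $X$ contains $\Lambda_\delta\otimes\bar\QQ$, and its part with $p-q=2$ is one-dimensional. If $X$ were rational, this atom would be the cohomology of a minimal surface with $p_g=1$. By Noether's formula such a surface has $b_2=22-8q-K^2\le22$, where $q$ is its irregularity. Its transcendental lattice thus has rank at most $21$, a contradiction.
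\end{proof}

\begin{remark}
Riemann--Roch gives $\chi(T_X)=-28$ for $X_{52}$. Its degree, its $h^0(-K)$ and its number of virtual moduli therefore agree with those predicted by the sphere $K_5$ in \cite[Table 1]{CI}. We do not prove that $X_{52}$ degenerates to the Stanley--Reisner scheme of the cone over $K_5$. Nor do we claim that the families $\mathcal F(Y)$ contain all deformations of their members. Corollary \ref{hk} is a statement about Hodge structures, and it remains to construct $M$ from curves or sheaves on $X$.
\end{remark}

\begin{thebibliography}{BFGMP}\small
\bibitem[AW]{AW} M.~Andreatta and J.~Wi\'sniewski, \emph{On contractions of smooth varieties}, J. Algebraic Geom. 7 (1998).
\bibitem[BD]{BD} A.~Beauville and R.~Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris 301 (1985).
\bibitem[BFGMP]{BFGMP} V.~Benedetti, A.~Fay, J.~Gu\'er\'e, L.~Manivel and N.~Perrin, \emph{An atomic criterion for irrationality without quantum computations}, arXiv:2607.26718.
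\bibitem[BFMT]{BFMT} M.~Bernardara, E.~Fatighenti, L.~Manivel and F.~Tanturri, \emph{Fano fourfolds of K3 type}, arXiv:2111.13030.
\bibitem[BP]{BP} J.~B\"ohm and S.~A.~Papadakis, \emph{Stellar subdivisions and Stanley--Reisner rings of Gorenstein complexes}, Australas. J. Combin. 55 (2013).
\bibitem[CI]{CI} J.~A.~Christophersen and N.~O.~Ilten, \emph{Degenerations to unobstructed Fano Stanley--Reisner schemes}, extended arXiv version; see also Math. Z. 278 (2014).
\bibitem[dCM]{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem[DK]{DK} O.~Debarre and A.~Kuznetsov, \emph{Gushel--Mukai varieties: linear spaces and periods}, Kyoto J. Math. 59 (2019).
\bibitem[DM]{DM} O.~Debarre and E.~Macr\`i, \emph{On the period map for polarized hyperk\"ahler fourfolds}, Int. Math. Res. Not. (2019).
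\bibitem[DV]{DV} O.~Debarre and C.~Voisin, \emph{Hyper-K\"ahler fourfolds and Grassmann geometry}, J. Reine Angew. Math. 649 (2010).
\bibitem[EV]{EV} H.~Esnault and E.~Viehweg, \emph{Vanishing and non-vanishing theorems}, Ast\'erisque 179--180 (1989).
\bibitem[Fa]{Fa} E.~Fatighenti, \emph{Topics on Fano varieties of K3 type}, arXiv:2206.06204.
\bibitem[Fr]{Fr} A.~Frassineti, \emph{Prime Fano fourfolds in classical and generalized Grassmannians}, arXiv:2609.09310.
\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Ka]{Ka} M.~Kapustka, \emph{Geometric transitions between Calabi--Yau threefolds related to Kustin--Miller unprojections}, arXiv:1005.5558.
\bibitem[KK]{KK} G.~Kapustka and M.~Kapustka, \emph{Primitive contractions of Calabi--Yau threefolds I}, arXiv:math/0703810.
\bibitem[KKPY]{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
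\bibitem[KR]{KR} M.~Kapustka and K.~Ranestad, \emph{Vector bundles on Fano varieties of genus ten}, Math. Ann. 356 (2013).
\bibitem[K\"u]{Kue} O.~K\"uchle, \emph{On Fano 4-folds of index 1 and homogeneous vector bundles over Grassmannians}, Math. Z. 218 (1995).
\bibitem[Kuz]{Kuz} A.~Kuznetsov, \emph{K\"uchle fivefolds of type c5}, Math. Z. 284 (2016).
\bibitem[LP]{LP} M.~Levine and R.~Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. 176 (2009).
\bibitem[LW]{LW} A.~Libgober and J.~Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. 32 (1990).
\bibitem[Ni]{Ni} V.~V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).
\bibitem[PZ]{PZ} Yu.~Prokhorov and M.~Zaidenberg, \emph{Fano--Mukai fourfolds of genus 10 as compactifications of $\CC^4$}, Eur. J. Math. 4 (2018), arXiv:1706.04926.
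\bibitem[RYY]{RYY} S.~Rao, S.~Yang and X.~Yang, \emph{Dolbeault cohomologies of blowing up complex manifolds II: bundle-valued case}, J. Math. Pures Appl. 133 (2020).
\bibitem[Wa]{Wa} J.~Wang, \emph{Families of smooth Fano fourfolds of Picard rank 1 without Bott vanishing}, arXiv:2606.13466.
\end{thebibliography}
\end{document}
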